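\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathrsfs,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\font\cyr=wncyr10
\newcommand{\Sha}{\hbox{\cyr X}}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\A}{\mathbf A}
\newcommand{\T}{\mathbf T}
\newcommand{\OO}{\mathcal O}
\newcommand{\Ob}{\overline{\mathcal O}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Tr}{\operatorname{Tr}}

\title[Cube sums over totally real fields]{A $3$-converse theorem for cube sums\\ over totally real fields}
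\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a totally real field in which $3$ splits completely, and let $n\in F^\times$ be prime to $3$. We prove the $3$-converse to the theorem of Gross--Zagier and Kolyvagin for the curve $x^3+y^3=n$ over $F$: if the $3^\infty$-Selmer corank is zero or one, then it equals the analytic rank and the Mordell--Weil rank. The reduction at $3$ is additive, and nothing is assumed about the degree, the Galois group or the class number of $F$. Sylvester's conjecture is the case $F=\Q$ with $n$ prime.

The proof compares a unitary theta element with the Pfaffian of a Selmer complex in families of tamely ramified characters. Heegner points show that the Pfaffian divides the theta element. Smith theory for the cube roots of unity, acting on a supersingular abelian scheme, shows that the theta element has the largest pole which the Pfaffian can have. The quotient is therefore a unit.
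\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The cube-sum problem over a number field}
Let $F$ be a number field. Which $n\in F^\times$ are sums of two cubes in $F$? The cubic $x^3+y^3=n$ is $3$-isogenous to
\[
 E_n:\quad y^2+ny=x^3,
\]
so it has solutions whenever $E_n(F)$ is infinite. Descent gives access to
\[
 s(n)=\operatorname{corank}_{\Z_3}\Sel_{3^\infty}(E_n/F),
\]
but does not produce points. For $F=\Q$ and a prime $n\equiv4,7,8\pmod9$ one has $s(n)=1$, and the existence of a solution is Sylvester's conjecture. Yin proved it for the classes $4$ and $7$, and Burungale and Tian for the class $8$ \cite{BT}. As is observed in \cite[\S1.2.2]{BT}, the general statement behind it is a converse theorem at the additive prime $3$. We prove such a theorem over totally real fields.

\begin{theorem}\label{thm:main}
Let $F$ be a totally real field in which $3$ splits completely, and let $n\in F^\times$ be a unit at the primes above $3$. If $s(n)\le1$, then
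\[
 \ord_{s=1}L(s,E_n/F)=\operatorname{rank}E_n(F)=s(n),\qquad\#\Sha(E_n/F)<\infty .
\]
\end{theorem}

The hypothesis can be checked by cubic residue symbols. Call a finite place $v$ \emph{bad} if $v\mid3$ or $3\nmid v(n)$. Let $t(n)$ be the number of bad places with $Nv\equiv2\pmod3$, plus the number of places above $3$ at which $n$ is not a cube. Let $\mathfrak S(n)\subset F^\times/F^{\times3}$ consist of the classes which are locally powers of $n$ at the bad places and have valuation divisible by $3$ elsewhere.

\begin{corollary}\label{cor:criterion}
Let $F$ and $n$ be as in Theorem~\ref{thm:main}. If $t(n)=1$ and $\mathfrak S(n)$ is generated by $n$, then $E_n/F$ has analytic rank one and $n$ is a sum of two cubes in $F$.
\end{corollary}

For $F=\Q$ both conditions hold for all primes $n\equiv4,7,8\pmod9$, so the three cases of Sylvester's conjecture receive one proof. The criterion applies over every field in the theorem.

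\begin{corollary}\label{cor:primes}
For each such $F$ there are an ideal $\mathfrak m$ and a set of primes $\mathfrak q$ of positive density for which some $n$ with $(n)=\mathfrak m\mathfrak q\mathfrak b^3$ satisfies the conditions of Corollary~\ref{cor:criterion}. If the class number of $F(\sqrt{-3})$ is prime to $3$, one may take $\mathfrak m=(1)$ and all $\mathfrak q$ with $N\mathfrak q\equiv8\pmod9$.
\end{corollary}

\subsection{Prior work}

\subsubsection{Converse theorems}
For CM curves over $\Q$, Burungale and Tian proved the rank-one converse at good ordinary primes $p>3$ and the rank-zero converse at all primes \cite{BT20,BT0}. Supersingular and ramified primes are the subject of preprints of Kriz and of Fan--Wan \cite{Kr,FW}. These works rest on elliptic units, which are not available for CM fields of higher degree. OpenAI has announced the converse for all elliptic curves over $\Q$ at all primes \cite{OA}; see \cite{BTn} for an exposition. That announcement contains the case $F=\Q$ of Theorem~\ref{thm:main}. We use none of these results.

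Over totally real fields, the lower bounds for Selmer groups known to us come from Eisenstein congruences at ordinary primes \cite{Hs,Wan}; see \cite{Li} for a conditional result in rank one. They do not apply to $E_n$ at $3$, where the reduction is potentially supersingular.

\subsubsection{Sources of the method}
Deforming along anticyclotomic characters ramified only at auxiliary primes, so that nothing changes at $p$, is the main idea of \cite{OA}. We take limits over such primes in the manner of Sweeting \cite{Sw}. The auxiliary Rankin--Selberg factorization comes from \cite{BT20,BT}, and the two reciprocity laws of \S\ref{sec:rec} are variants of those of Bertolini--Darmon \cite{BDJ,BD} and Nekov\'a\v r \cite{N3}. Theta values as square roots of central values are due to Rodriguez-Villegas--Zagier and Yang \cite{RVZ,Ya}, and skew presentations of Selmer groups to Nekov\'a\v r and Mazur--Rubin \cite{N1,MR}. Upgrading one divisibility to an equality by a congruence goes back to Greenberg--Vatsal \cite{GV}. Smith theory was applied to automorphic forms, in a different way, by Treumann--Venkatesh \cite{TV}.

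\subsection{Outline of the proof}
Put $K=F(\omega)$, where $\omega^2+\omega+1=0$. The Hecke character of $E_n$ is $\psi\chi_n$, where $\psi$ belongs to $E_1$ and $\chi_n$ is cubic and anticyclotomic.

\subsubsection{One divisibility}
We place $\chi_n$ in a family of anticyclotomic characters of $3$-power order, with local coefficient ring $\Lambda$. A theta element $\Theta\in\Lambda$ interpolates square roots of the central values, and an alternating matrix $M$ presents the Selmer group. CM points on Shimura curves show that $\Theta$ annihilates the Selmer group, up to a bounded power of $3$. An induction on the corank, which adds variables to $\Lambda$, strengthens this to $\Pf M\mid\Theta$.

\subsubsection{The pole}
When all tame ramification is removed, the global units $\mu_3$ stabilize the level, and $\Theta$ may acquire the denominator $3$. We show that it does. Indeed $\mu_3$ acts on a CM abelian scheme with a single fixed point in characteristic $3$, and so the theta function cannot be a norm near that point. The Pfaffian can have no worse pole. Hence $\Theta/\Pf M$ is a unit, even when the class group forces the Selmer group to be large.

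\subsubsection{Rank one}
Suppose that $s(n)=1$. We apply the equality over a quadratic extension of $F$, to characters ramified at a prime $\mathfrak l$ inert in $K$. The unweighted theta sum at $\mathfrak l$ vanishes, and the equality shows that its first derivative does not. This parallels the division before a vanishing trace in \cite{BT}. A form of Mazur's principle then shows that a Heegner point has infinite order.

\subsection{Vistas}
We do not treat fields in which $3$ fails to split completely, nor general $n$ divisible by $3$. The Tate class of \S\ref{sec:pole} still exists in these cases, but we can detect it by the required local vectors only for unit twists over $\Q_3$.

\subsection{Organization}
Section~\ref{sec:descent} records the descent. Sections~\ref{sec:theta} and~\ref{sec:pole} construct the theta elements and find their pole. Sections~\ref{sec:rec}--\ref{sec:mc} prove the main conjecture in tame families, and Section~\ref{sec:end} deduces the main results.

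\subsection{Notation and conventions}
Throughout, $F$ is totally real of degree $d$, the prime $3$ splits completely in $F$, and $\A=\A_F$. We write $c$ for complex conjugation, $\eta_K$ for the quadratic character of $K/F$, and $\lambda=1-\omega$. A prime of $F$ is \emph{split} or \emph{inert} if it is so in $K$. A split prime comes with a chosen place $w$ of $K$ above it, and is often denoted by $w$.

Fix an isomorphism $\iota:\mathbf C\simeq\overline\Q_3$. Let $\Ob$ be the valuation ring of $\overline\Q_3$; \emph{integral} means $\Ob$-valued. Let $\OO\subset\Ob$ be the ring of integers of a sufficiently large finite extension of $\Q_3$, with uniformizer $\pi$.

For $w\nmid3$, the value $\psi(w)$ is the generator congruent to $1$ modulo $3$ of the norm of $w$ to $\Q(\omega)$. Hecke characters are viewed as $3$-adic Galois characters through arithmetic Frobenius. Thus $\psi$ is the action on the Tate module of $E_1$, and $\psi\psi^c$ is the cyclotomic character.

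Let $\T$ be the torus $K^\times/F^\times$, identified with the norm-one torus by $z\mapsto z/\bar z$. Characters of $[\T]=\T(F)\backslash\T(\A_f)$ are anticyclotomic characters of $K$. Let $U=\prod U_v$ be the maximal compact subgroup of $\T(\A_f)$, and put $\Cl=[\T]/U$.

\part{Theta elements}

\section{Descent}\label{sec:descent}

This section determines the local descent images and the parity of $s(n)$. Let $n$ be a unit at $3$. The point $(0,0)$ generates the kernel of a $3$-isogeny $\phi$. The descent map of the dual isogeny is induced by the function $y$.

\begin{lemma}\label{lem:local}
The image of $E_n(F_v)$ in $F_v^\times/F_v^{\times3}$ is generated by $n$ if $v$ is bad. At the other finite places it consists of the unit classes.
\end{lemma}

\begin{proof}
The second case is that of good reduction. Let $v$ be bad, and use $y(y+n)=x^3$. The point $(0,-n)$ gives the class of $n$. If $v(y)<v(n)$, then $(y+n)/y$ is a cube, and hence so is $y$. If one of $y$ and $y+n$ has valuation greater than $v(n)$, the other is $\pm n$ times a cube. (For $v\mid3$, note that the non-zero valuations here are multiples of $3$.) In the remaining case $v(y)=v(y+n)=v(n)$, which forces $v\mid3$. If $n$ is not a cube, it generates $\Z_3^\times/\Z_3^{\times3}$. If $n=1$, then $y\equiv1\pmod3$ and $y(y+1)\equiv2\pmod9$, which is impossible.
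\end{proof}

\begin{lemma}\label{lem:parity}
One has $s(n)\le2\dim\mathfrak S(n)-t(n)$ and $s(n)\equiv t(n)\pmod2$. The root number of $E_n/F$ is $(-1)^{t(n)}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:local}, $\mathfrak S(n)$ is the Selmer group of the dual of $\phi$. The local conditions for $\phi$ are the orthogonal ones, so the Greenberg--Wiles formula gives
\begin{equation}\label{eq:GW}
 \dim\Sel_\phi(E_n)-\dim\mathfrak S(n)=1-t(n).
\end{equation}
The corank $s(n)$ is at most $\dim\Sel_\phi(E_n)+\dim\mathfrak S(n)-1$, and has the same parity \cite{Cas}. The local root number is $-1$ at the real places, at the inert bad places, and at the places above $3$ where $n$ is a cube. It is $+1$ elsewhere.
\end{proof}

\section{Unitary theta periods}\label{sec:theta}

We recall the Weil representation of $\T$ and its relation to central values, and bound the denominators of theta values.

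\subsection{The Weil representation}
For totally positive $\delta\in F$, give $K$ the symplectic form $\delta\Tr_{K/F}(x\bar y/\sqrt{-3})$. Let $\rho$ be the Schr\"odinger representation of its Heisenberg group on $\mathcal S(\A)$, taken with respect to a fixed basis of $K$, with $\delta$ absorbed in the additive character. Let $\Phi_\infty$ be the Gaussian on which $\T(F_\infty)$ acts by scalars, with $\Phi_\infty(0)=1$. For $\Phi\in\mathcal S(\A_f)$ put
\[
 \theta(\Phi)=\sum_{a\in F}\Phi_\infty(a)\Phi(a).
\]
A \emph{lattice vector} at $v$ is an eigenvector for a self-dual $\OO_{K_v}$-lattice, scaled so that its non-zero values are roots of unity. For $v\nmid3$, its translates under $\rho$ span the integral functions. We write $\mathcal S^{(3)}$ for the integral functions on the finite ad\`eles away from $3$.

Let $\xi=\psi\chi$, with $\chi$ a character of $[\T]$. Kudla's splitting attached to $\xi$ gives a representation $r=r_{\delta,\xi}$ of $\T(\A)$. For the appropriate sign of the additive character it has the following properties \cite{HKS,Ya}.

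\begin{enumerate}[label=(W\arabic*)]
\item One has $r_{\delta,\xi\chi'}=\chi'r_{\delta,\xi}$ and $r(t)\rho(x)r(t)^{-1}=\rho(tx)$. The vector $\Phi_\infty$ is fixed by $\T(F_\infty)$, and $\theta$ is invariant under $\T(F)$.
\item At a split prime there is a model, with the same integral functions, in which the lattice vector is $1_{\OO_w}$ up to a unit and $r(t)\Phi(y)=\xi_w(t)|t|\Phi(ty)$.
\item At a non-split place $v$, exactly one class of $\delta$ modulo local norms admits a $\T(F_v)$-fixed vector, and this vector is unique up to a scalar. If $v\nmid6$ and $\xi_v$ is unramified, it is a lattice vector. These classes come from a global $\delta$ if and only if $\xi$ has root number $+1$.
\item Put $I(\Phi)=\sum_{t\in\Cl}\theta(r(t)\Phi)$ for $\Phi$ fixed by $U$. Let $P$ be a finite set of finite places containing those ramified in $\xi$. Let $\Phi,\Phi'$ be $U$-fixed pure tensors which are lattice vectors outside $P$ and equal $\xi_w^{-1}1_{\OO_w^\times}$ at the split places of $P$. The Rallis inner product formula reads
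\[
 I(\Phi)\overline{I(\Phi')}=C_K\,L^P(1,\xi)\,\langle\Phi_\infty\Phi,\Phi_\infty\Phi'\rangle\prod_{v\in P}L(1,\eta_{K,v}),
\]
where $C_K\ne0$ depends only on $K$.
\end{enumerate}
The action $r$ away from $3$ preserves $\mathcal S^{(3)}$.

\subsection{Bounded denominators}

\begin{lemma}\label{lem:bounded}
Fix $\Phi_3\in\mathcal S(F\otimes\Q_3)$ and a compact subset of $(F\otimes\Q_3)^\times$. For $\delta$ in this subset and $\Phi\in\mathcal S^{(3)}$, the valuation of $\theta(\Phi_3\otimes\Phi)$ is bounded below.
\end{lemma}

\begin{proof}
This number is the value at a fixed CM point $\tau_0$ of the Hilbert modular form
\[
 f(\tau)=\sum_a(\Phi_3\otimes\Phi)(a)\,e^{\pi i\Tr(\delta a^2\tau)}
\]
of weight $1/2$. The $3$-part of its level is bounded. Consider the translates of $f^8$ under a congruence group which has the same level as $f^8$ away from $3$ and level one at $3$. They are obtained by replacing $\Phi_3$ by members of a fixed finite set. Thus, after $f$ is multiplied by a fixed power of $3$, their elementary symmetric functions have level prime to $3$ and integral $q$-expansions. By the $q$-expansion principle these are integral modular forms. The abelian variety at $\tau_0$ has good reduction over $\Ob$. Hence $f(\tau_0)^8$, divided by a fixed period, is integral.
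\end{proof}

\section{The pole of the theta element}\label{sec:pole}

The main result of this section is Proposition~\ref{prop:smith}, which computes theta values in the Tate cohomology of $\mu_3$. We then define the theta elements and deduce that they have a pole.

For $v\mid3$, let $Z_v$ be the quotient of $\T(F_v)$ by the elements congruent to $\pm1$ modulo $3$. It has order three and is generated by $\omega$. Its characters are the local characters $\chi_n$ with $n\in\Z_3^\times$. Write $N_v$ for its norm element. Fix a set $\Sigma$ of places above $3$ of \emph{even} cardinality, and put
\[
 \mathbf E=\bigotimes_{v\in\Sigma}\Z_3[Z_v]/(N_v).
\]
This is a self-dual $U$-module. Under the diagonal subgroup $\mu_3\subset\T(F)$, it is the sum of $\Z_3$ and a free module, because $|\Sigma|$ is even. In particular $\widehat H^0(\mu_3,\mathbf E)=\Z/3$, with trivial action of $U$.

\subsection{Smith theory}

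\begin{proposition}\label{prop:smith}
There are a totally positive $\delta$, a product $\Phi^0$ of lattice vectors away from $3$, a $U$-stable $\Ob$-module $W\subset\mathcal S(F\otimes\Q_3)$, and a multiple $\vartheta$ of $\theta$, with the following properties for $r=r_{\delta,\psi}$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The functional $\vartheta$ is integral on $W\otimes\mathcal S^{(3)}$.
\item The vector $\Phi^0$ is fixed by $U$, and $W\simeq\mathbf E\otimes\Ob$.
\item The functionals $a(t)=\vartheta(r(t)(\,\cdot\otimes\Phi^0))\in W^*$, for $t\in\T(\A_f)$, all represent the same generator of $\widehat H^0(\mu_3,W^*)\simeq\Ob/3$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: an abelian scheme.} For $v\mid3$ put $j_v=2$ if $v\in\Sigma$ and $j_v=1$ otherwise. Take an id\`ele generating the inverse different $\mathfrak d_F^{-1}$, with components $j_v$ above $3$ and $1$ at infinity. The discriminant of $F$ is a square in $\Q_3$, so $\eta_K$ takes the value $(-1)^{|\Sigma|}=1$ on this id\`ele. It is therefore $\delta$ times a norm, for some totally positive $\delta\in F$. We obtain an ideal $\mathfrak a$ of $K$ with $\delta\mathfrak a\bar{\mathfrak a}\mathfrak d_F=\OO_K$, such that $(\mathfrak a_v,\delta x\bar x)\simeq(\Z_3[\omega],j_vx\bar x)$ for $v\mid3$.

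Let $\mathcal E$ be the good model over $\Ob$ of $\mathbf C/\Z[\omega]$, and let $\mathcal L_0$ be the line bundle of its origin. Put $\mathcal A=\mathfrak a\otimes_{\Z[\omega]}\mathcal E$. The symplectic form and the semicharacter $(-1)^{\Tr_{F/\Q}(\delta x\bar x)}$ define a symmetric ample line bundle $\mathcal L$ of degree one on $\mathcal A$, invariant under $\mu_3$. Let $s$ generate $H^0(\mathcal A,\mathcal L)$. The same data define lattice vectors $\Phi^0_v$ at all finite places, each an eigenvector for $U_v$. Let $\Phi^0$ and $\Phi_3^0$ be their products away from $3$ and at $3$.

\emph{Step 2: local sections.} The $3$-divisible group of $\mathcal A$ is connected. Hence
\[
 \mathcal M=\varprojlim_kH^0(\mathcal A[3^k],\mathcal L)
\]
is the completed stalk of $\mathcal L$ at the origin of the special fibre. Here and below we work over a finite extension of $\Z_3$ and then extend scalars to $\Ob$.

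The theta group scheme of $[3^k]^*\mathcal L$ has a canonical symmetric section over $\mathcal A[3^{2k}]$: if $g$ lifts $y/2$ and $g'$ is its conjugate by $[-1]$, send $y$ to $gg'^{-1}$. This trivializes $[3^k]^*\mathcal L$ on $\mathcal A[3^{2k}]$, and the descent datum to $\mathcal A[3^k]$ is the square root of the Weil pairing. Thus $\mathcal M$ is a module of functions on $K\otimes\Q_3$ which depends only on the polarized $3$-divisible group. By Step~1 it equals the corresponding module for $(\mathcal E^d,\boxtimes_v\mathcal L_0^{j_v})$, compatibly with $\mu_3$.

The map $\Phi\mapsto\bigl(z\mapsto\sum_a(\rho(z)\Phi_\infty)(a)\Phi(a)\bigr)$ identifies $\mathcal S(\A_f)$ with the union of the spaces $H^0(\mathcal A_{\mathbf C},[m]^*\mathcal L)$. It takes $\rho$ to the action of the theta groups, and $\theta$ to evaluation at the origin \cite[\S\S3--5]{Mum}. Isogenies of degree prime to $3$ are \'etale, and the elements of finite order in their theta groups preserve integral sections. So there is a multiple $\vartheta$ of $\theta$ such that
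\begin{equation}\label{eq:section}
 \bigl(x\mapsto\vartheta(\rho(x)\Phi_3^0\otimes\Phi)\bigr)\in\mathcal M\qquad(\Phi\in\mathcal S^{(3)}),
\end{equation}
and such that this function is $s$ for $\Phi=\Phi^0$.

\emph{Step 3: localization.} For $j=1,2$ put $H_j=H^0(\mathcal E,\mathcal L_0^j)$. The special fibre of $\mathcal E[\lambda]$ has length three and is supported at the origin. There the sections of $H_1$ vanish to order one, and those of $H_2$ to order zero or two. Hence restriction maps $H_j$ isomorphically onto the part of $H^0(\mathcal E[\lambda],\mathcal L_0^j)$ of parity $(-1)^j$. Restriction to $\mathcal A[\lambda]$, followed by projection to these parts, gives a $\mu_3$-equivariant retraction
\[
 \mathrm{res}:\mathcal M\longrightarrow H=\bigotimes_{v\mid3}H_{j_v}.
\]
A vector $\sum a_x\rho(x)\Phi^0_3$, with $x\in\lambda^{-1}\mathfrak a\otimes\Z_3$, defines the functional $f\mapsto\sum a_xf(x)$ on $\mathcal M$. Let $W$ consist of the vectors whose functionals lie in $H^*\circ\mathrm{res}$. It is stable under $U$, and (i) follows from \eqref{eq:section}.

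Twist the action of $\mu_3$ on $\mathcal L$ so that $s$ is invariant. The action on $\mathcal A$ is free outside $\mathcal A[\lambda]$, and Tate cohomology is killed by $3$. So the Tate cohomology sheaves of $\mathcal L$ on $\mathcal A/\mu_3$ are supported at the origin of the special fibre. Since $\mathcal L$ has no higher cohomology, the two hypercohomology spectral sequences give
\[
 \Ob/3=\widehat H^0(\mu_3,H^0(\mathcal A,\mathcal L))\xrightarrow{\ \sim\ }\widehat H^0(\mu_3,\mathcal M).
\]
The same argument on $\mathcal E^d$ shows that $H\to\mathcal M$ is an isomorphism on Tate cohomology. Therefore so is $\mathrm{res}$, and $\mathrm{res}(s)$ generates $\widehat H^0(\mu_3,H)\simeq\Ob/3$. In other words, $a(1)$ generates $\widehat H^0(\mu_3,(W\otimes\Phi^0)^*)\simeq\Ob/3$.

\emph{Step 4: translation.} Let $w$ be split, with uniformizer $\varpi$. By (W2),
\begin{equation}\label{eq:euler}
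 1_{\OO_w^\times}=\Bigl(1-\frac{\psi(w)}{Nw}\,r(\varpi^{-1})\Bigr)1_{\OO_w}.
\end{equation}
The left side is a norm from $\mu_3$, which acts freely on $\OO_w^\times$. Also $\psi(w)\equiv Nw\equiv1\pmod3$. By (i), $a(t)$ and $a(t\varpi^{-1})$ have the same Tate class. The elements $\varpi$ generate a dense subgroup of $[\T]$, so the class of $a(t)$ is constant.

The kernel of $\T(F_v)\to Z_v$ acts on $W$ by scalars. The group $\mu_3$ acts on $H_2$ by two distinct characters, and acts non-trivially on the special fibre of $\mathbf P(H_2)=\mathcal E/\pm1$. Hence $H_2$ is a cyclic module, and $W\otimes\Phi^0\simeq\mathbf E\otimes\Ob(\gamma)$ for a character $\gamma$ of $U$ of finite order. As $\widehat H^0$ is non-zero, $\gamma$ is trivial on $\mu_3$. Then $U$ acts on $\widehat H^0$ by $\gamma^{-1}$, and the constancy gives $\gamma\equiv1\pmod3$. Thus $\gamma=1$, which proves (ii) and (iii).
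\end{proof}

\subsection{The theta elements}

\begin{definition}
Let $P$ be a finite set of split primes and $R$ a finite flat reduced local $\OO$-algebra. A character $\chi:[\T]\to R^\times$ of $3$-power order has \emph{type $(\Sigma,P)$} if it is trivial on $U_v$ for $v\notin\Sigma\cup P$, and for $v\in\Sigma$ it factors through $Z_v$ with $\chi(N_v)=0$. If $\chi$ is unramified at a split prime $w$, put
\[
 e_w=1-\psi(w)\chi(w)/Nw .
\]
\end{definition}

Fix a generator $\mathbf e$ of the $U$-invariants of $W\otimes\mathbf E$. Evaluation at $\mathbf e$ is an isomorphism $W^*\simeq\mathbf E\otimes\Ob$. For $\chi$ of type $(\Sigma,P)$, let $\Phi_\chi$ be the tensor product of the image of $\mathbf e$ in $W\otimes_\OO R$, of the functions $\chi_w^{-1}1_{\OO_w^\times}$ for $w\in P$, and of the $\Phi^0_v$ elsewhere. It is fixed by $U$ under $r_{\delta,\psi\chi}$. Put
\[
 \widetilde\Theta_P(\chi)=\frac13\sum_{t\in\Cl}\vartheta(r_{\delta,\psi\chi}(t)\Phi_\chi)\in\tfrac13\,\Ob\otimes_\OO R.
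\]
Let $\Delta_P$ be the maximal $3$-group quotient of $[\T]$ which kills $U_v$ for $v\notin\Sigma\cup P$ and $\ker(U_v\to Z_v)$ for $v\in\Sigma$. Put $R_P=\OO[\Delta_P]/(N_v:v\in\Sigma)$. This ring is free over $\mathbf E\otimes\OO$ if $P\ne\emptyset$. For $P=\emptyset$ it is free over the coinvariants $\mathbf E_{\mu_3}\otimes\OO$, on a basis indexed by the $3$-part of $\Cl$. In both cases it is flat over $\OO$ and carries a tautological character.

\begin{corollary}\label{cor:pole}
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $P\ne\emptyset$, then $\widetilde\Theta_P(\chi)$ is integral.
\item If $\chi$ is unramified at $w\in P$, then $\widetilde\Theta_P(\chi)=e_w\widetilde\Theta_{P\setminus\{w\}}(\chi)$.
\item For the tautological character of $R_\emptyset$, the element $3\widetilde\Theta_\emptyset$ is non-zero modulo the maximal ideal of $\Ob$.
\end{enumerate}
\end{corollary}

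\begin{proof}
If $P\neq\emptyset$, then $\Phi_\chi$ is the norm from $\mu_3$ of an integral vector, and $\vartheta$ is $\mu_3$-invariant. This gives (i). Part (ii) follows from \eqref{eq:euler}. By Proposition~\ref{prop:smith}(iii), the images of all the $a(t)$ in $\mathbf E_{\mu_3}\otimes\Ob/3$ equal one $U$-invariant element $b$. It has a unit coefficient on the summand $\Z_3$ of $\mathbf E$. Thus $3\widetilde\Theta_\emptyset$ is congruent modulo $3$ to $hb$ times the sum of the basis elements, where $h$ is the prime-to-$3$ part of $\#\Cl$.
\end{proof}

Choose an $\OO$-linear map $\mathrm{pr}:\Ob\to\OO$ with $\mathrm{pr}(3\widetilde\Theta_\emptyset)\notin\pi R_\emptyset$, and put $\Theta_P=\mathrm{pr}(\widetilde\Theta_P)$. Parts (i) and (ii) hold for $\Theta_P$ as well.

Part (iii) for $\Sigma=\emptyset$ has a further use. It provides a character $\chi_2$ of $\Cl$ of $3$-power order, an element $\delta_2$, and a vector $\Phi_2$ whose period $I(\Phi_2)$ for $r_{\delta_2,\psi\chi_2}$ is non-zero. We fix these \emph{complementary data}.

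\part{Selmer groups in tame families}

\section{Two reciprocity laws}\label{sec:rec}

We realize a product of two theta periods as a toric period on a definite quaternion algebra. Such a period annihilates a Selmer group (Proposition~\ref{prop:first}). After a change of sign it detects a Heegner point (Proposition~\ref{prop:second}). Neither proof uses a multiplicity one theorem modulo $3$. For the geometry of Shimura curves at a prime of bad reduction we refer to \cite{Car,Jar} and \cite[\S1]{N3}.

\subsection{Quaternionic theta forms}\label{subsec:g}
Let $\chi_1:[\T]\to R^\times$ have $3$-power order. Let $\Phi_1$ be $U$-fixed under $r_{\delta_1,\psi\chi_1}$ and integral away from $3$. Put
\[
 \mu=\psi(\chi_1\chi_2)^{1/2},\qquad\nu=(\chi_1/\chi_2)^{1/2},
\]
so that $\mu\nu=\psi\chi_1$ and $\mu\nu^{-1}=\psi\chi_2$. Let $V$ be the Hermitian plane $\langle\delta_1,\delta_2\rangle$. The Weil representation $r_\mu$ of $\mathrm U(V)$ restricts to $r_{\delta_1,\mu}\otimes r_{\delta_2,\mu}$ on $\T\times\T$. With $z$ central, define
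\[
 g(h)=\sum_{z\in\Cl}(\theta\otimes\theta)\bigl(r_\mu(zh)(\Phi_1\otimes\Phi_2)\bigr).
\]
Let $B\supset K$ be the totally definite quaternion algebra $(K,-\delta_2/\delta_1)$. Modulo its center, the automorphic quotient of $\mathrm U(V)$ is open and closed in that of $B^\times/F^\times$, and $\T\times1$ corresponds to $K^\times/F^\times$. We extend $g$ by zero. It has the following properties.
\begin{enumerate}[label=(G\arabic*)]
\item One has $g(hu)=\nu(u)^{-1}g(h)$ for $u\in U$, and
\[
 \operatorname{per}(g):=\sum_{t\in\Cl}\nu(t)g(t)=I(\Phi_1)I(\Phi_2).
\]
\item The denominators of $g$ are bounded in terms of the data at $3$.
\item At the places of hyperspecial level, $T_vg=a_vg$, where $a_v$ is the trace of $\Fr_v$ on $\operatorname{Ind}_K^F\mu$.
\end{enumerate}
The first is a change of variables. For the second, weak approximation allows us to take $h$ trivial at $3$. Then $r_\mu(h)$ preserves integral functions, and Lemma~\ref{lem:bounded} applies. For the third we may take $R\subset\mathbf C$. At a split place $\mathrm{GL}_2$ acts linearly on functions of two variables, as in (W2), and the coinvariants of the center have Hecke eigenvalue $\mu(w)+\mu(\bar w)$. The eigenvalues at split places force each automorphic constituent of $g$ to correspond to the representation $\pi_\mu$ induced from $\mu$.

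We call a function satisfying (G3) and the first identity of (G1) a \emph{$(\mu,\nu)$-form}. Its level is always taken to contain $\A_f^\times$, to be normalized by $U$, and to be small enough at $3$ that all stabilizers are trivial.

\begin{lemma}\label{lem:CH}
Let $\mathcal N$ be a module over a $\Z_3$-algebra, with an action of $G_F$ in which every element satisfies its characteristic polynomial on $\operatorname{Ind}\mu$. For $\gamma\in G_K$ put
\[
 e=\mu(\gamma)-\mu^c(\gamma),\qquad j=2\gamma-\mu(\gamma)-\mu^c(\gamma).
\]
Then $j^2=e^2$, and $j$ commutes with $G_K$ and anticommutes with $G_F\setminus G_K$. The group $G_K$ acts on $e(e+j)\mathcal N$ by $\mu$, and on $e(e-j)\mathcal N$ by $\mu^c$.
\end{lemma}

\begin{proof}
Let $\sigma\notin G_K$ and $\tau\in G_K$, and write $\det$ for the determinant of $\operatorname{Ind}\mu$. The relations $\sigma^2=-\det\sigma$ and $(\sigma\tau)^2=-\det(\sigma\tau)$ give
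\[
 \sigma^{-1}\tau\sigma=\det(\tau)\tau^{-1}=\mu(\tau)+\mu^c(\tau)-\tau .
\]
The first equality shows that $G_K$ acts through an abelian group. The second gives the anticommutation. On $(e+j)\mathcal N$ the element $\gamma$ acts by $\mu(\gamma)$, and the second equality for $\tau$ and for $\gamma\tau$ yields $e(\tau-\mu(\tau))=0$. The other case is symmetric.
\end{proof}

We apply this with $\gamma$ a square in a small open subgroup of an inertia group at $3$, chosen so that $1$, $\psi(\gamma)$ and $\psi^c(\gamma)$ are distinct. Then $\mu(\gamma)=\psi(\gamma)$. If $\Fr_{v_0}$ is close to $\gamma$, the operator
\[
 T_0=T_{v_0}-Nv_0-1
\]
takes divisors to divisors of degree zero on each geometric component. It acts on $g$ by a scalar with the valuation of $(1-\psi(\gamma))(1-\psi^c(\gamma))$.

\subsection{Annihilation}

\begin{proposition}\label{prop:first}
Fix a finite extension $\OO'$ of $\OO$. There is a constant $C$, and for each $k$ an integer $k'\ge k$, with the following property. Let $\chi:[\T]\to R^\times$ have type $(\Sigma,P)$ with $P\ne\emptyset$, and suppose that it is $\OO$-valued at the places above $3$. Let $R\to\OO'/3^{k'}$ be an $\OO$-algebra map. Then $3^C\Theta_P(\chi)$ kills every class
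\[
 s\in H^1(K,(\OO'/3^k)(\psi\chi))
\]
which is trivial above $P$, unramified outside $3P$, and in the image of $H^1_f(K_v,\OO'(\psi\chi))$ for $v\mid3$.
\end{proposition}

\begin{proof}
In this proof a \emph{bounded} factor is a divisor of a power of $3$ independent of $k$, $\chi$ and $P$. Put $A=\OO'/3^{k'}$ and $\Psi=\psi\chi$. Form $g$ with $\Phi_1=\Phi_\chi$, rescale it, and apply $\mathrm{pr}$. We obtain an $A$-valued $(\mu,\nu)$-form whose period is a bounded multiple of $\Theta_P(\chi)$. Its level is fixed outside $P$, and hyperspecial at the split places outside $P$.

\emph{The class.} Let $\mathfrak l$ be inert and prime to the level, with $N\mathfrak l\equiv-1\pmod{3^{k'}}$. Switch the invariants of $B$ at $\mathfrak l$ and at one real place, and let $J$ be the Jacobian of the resulting Shimura curve, with maximal level at $\mathfrak l$. Let $\mathcal N$ be the largest quotient of $T_3J\otimes A$ on which the $T_v$ and $U$ act as they do on $g$. By the Eichler--Shimura relation, Lemma~\ref{lem:CH} applies to $\mathcal N$.

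The CM divisor $D=T_0\sum_{t\in\Cl}\nu(t)[t]$ is defined over an anticyclotomic extension $L/K$ in which $\mathfrak l$ splits completely. By Shimura reciprocity its Kummer class in $H^1(L,\mathcal N)$ is an eigenvector for $\operatorname{Gal}(L/K)$, with character $\nu^{\pm1}$. Since $\gamma\in G_L$, a bounded factor kills $\mathcal N^{G_L}$. So a bounded multiple of the class descends to $\kappa\in H^1(K,\mathcal N\otimes\nu^{\mp1})$.

\emph{The residue at $\mathfrak l$.} By the theorem of \v Cerednik--Drinfeld, $J$ has toric reduction at $\mathfrak l$. The vertices of the dual graph form two copies of the finite set on which $g$ is defined, and the CM points reduce to the points $t$ of one copy. The function $(g,0)$ is harmonic, because $T_{\mathfrak l}g=0=(N\mathfrak l+1)g$. It therefore defines a functional on the component group. Its value at $D$ is a bounded multiple of $\operatorname{per}(g)$.

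Let $\mathcal X$ be the character group of the torus, and let $\varphi\in G_F$ be a Frobenius element at $\mathfrak l$. In the sequence
\[
 0\to\mathcal X^\vee\otimes\Z_3(1)\to T_3J\to\mathcal X\otimes\Z_3\to0,
\]
the product $\varphi'$ of $\varphi$ and the Atkin--Lehner involution acts by $N\mathfrak l$ on the left and by $1$ on the right. The sequence therefore splits, compatibly with the $T_v$ and $U$. The functional on the component group lifts to $\mathcal X^\vee$, and by the splitting it extends to $\mathcal N$. The Kummer cocycle of $D$ takes a generator of tame inertia to an element $b$ of the left-hand term which lifts the class of $D$ in the component group. Hence the annihilator of $b$ in $\mathcal N$ kills a bounded multiple of $\operatorname{per}(g)$.

The operator $\varphi'$ exchanges $e(e+j)b$ and $e(e-j)b$ up to sign, and their sum is $2e^2b$. So the preceding assertion holds for each of them. One of the two characters $\mu\nu^{\mp1},\mu^c\nu^{\mp1}$ is $\Psi$ or $\Psi^c$. Project $\kappa$ to that component, use that $A$ is self-injective, and conjugate if necessary. This gives
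\[
 \kappa_{\mathfrak l}\in H^1(K,A(\Psi^c))
\]
whose residue at $\mathfrak l$ is a bounded multiple of $\Theta_P(\chi)$.

\emph{The other places.} The class $\kappa_{\mathfrak l}$ is unramified outside $3\mathfrak l$ and the level. At the non-split places of the level which are prime to $3$, a bounded factor kills the local cohomology. Let $v\mid3$. The level at $v$ is fixed, so by local--global compatibility \cite{Car2} there is a fixed finite extension $L'/K_v$ over which $J$ is semistable. We may assume that $L'$ contains $L$ and that $\Psi$ is crystalline over $L'$. A Kummer extension of $T_3J$ is then semistable with weights in $[0,1]$. Thus the extension defined by $\kappa_{\mathfrak l}|_{L'}$ is a quotient of two lattices in such a representation.

By a theorem of Liu \cite{Liu}, a $\Z_3$-representation all of whose finite quotients have this form is semistable. Also $H^1_{\mathrm{st}}=H^1_f$ for an elliptic curve with good reduction. The local cohomology groups are finite, so compactness gives a $k'$ such that $\kappa_{\mathfrak l}|_{L'}$ modulo $3^k$ comes from $H^1_f$. Hence $[L':K_v]$ kills the local pairing of $\kappa_{\mathfrak l}$ with $s$.

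\emph{The choice of $\mathfrak l$.} Global duality now shows that a bounded multiple of $\Theta_P(\chi)$ kills $s(\varphi^2)$. Let $K_0$ be the field cut out by $A(\Psi)$ and $A(\Psi^c)$. By Chebotarev, $\varphi$ may approximate $c\tau$ for any $\tau\in G_{K_0}$, and then $s(\varphi^2)=s(c\tau c)+s(\tau)$. Conjugating $\tau$ by $\gamma$ multiplies the two terms by $\psi^c(\gamma)$ and $\psi(\gamma)$. So a bounded multiple of $\Theta_P(\chi)$ kills $s|_{K_0}$. Finally $\psi(\gamma)-1$ kills the kernel of restriction to $K_0$, since $K_0/K$ is abelian.
\end{proof}

\subsection{Detecting a Heegner point}
Fix $\OO$-valued characters $\mu,\nu$ as above, an incoherent totally definite quaternion algebra containing $\A_K$, and a level. Let $X/F$ be the associated Shimura curve. For an inert prime $\mathfrak l$ of hyperspecial level, the set $Y_{\mathfrak l}$ of supersingular points is the finite set attached to the definite algebra obtained by switching the invariant at $\mathfrak l$. Its points are rational over the field $\mathbf F$ with $N\mathfrak l^2$ elements, and the CM points $[t]$ reduce to the points $t$.

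\begin{proposition}\label{prop:second}
Suppose that for arbitrarily large $k$ there are an inert prime $\mathfrak l$ with $N\mathfrak l\equiv-1\pmod{3^k}$ and a $(\mu,\nu)$-form $g:Y_{\mathfrak l}\to\OO/3^k$, and that the periods $\operatorname{per}(g)$ have bounded valuation. Then $L(s,\mu\nu)L(s,\mu\nu^{-1})$ has a simple zero at $s=1$.
\end{proposition}

\begin{proof}
We claim that a bounded multiple of $g$ kills the principal divisors supported on $Y_{\mathfrak l}$. Cohomology below is geometric, with coefficients in $\OO/3^k$, and $[\mu]$ denotes the subgroup on which the $T_v$ act by $a_v$. Lemma~\ref{lem:CH} applies to these subgroups, with $\mu^{-1}$ in place of $\mu$. In particular a Frobenius element $\varphi$ at $\mathfrak l$ satisfies $\varphi^2=1$ on them.

Let $X_0$ be the curve with Iwahori level at $\mathfrak l$, with its degeneracy maps $p_1,p_2$ to $X$ and its involution $w_{\mathfrak l}$. Its special fibre $\bar X_0$ consists of two copies of $\bar X$, with $y\in Y_{\mathfrak l}$ on the first glued to $\varphi y$ on the second. So $g$ defines a class $u\in H^1(X_0)[\mu]$ in the cohomology of the dual graph. We may assume that $w_{\mathfrak l}u=\epsilon u$, with $\epsilon=\pm1$. On the cohomology of the graph $\varphi=-w_{\mathfrak l}$. Hence $\varphi u=-\epsilon u$ and $\varphi ju=\epsilon ju$.

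By Lemma~\ref{lem:CH}, $e^2ju$ is fixed by inertia. The quotient of the inertia invariants by $H^1(\bar X_0)$ is the kernel of the monodromy map, which $T_0$ kills. Thus a bounded multiple $u'$ of $ju$ lies in $H^1(\bar X_0)$. Let $2v'\in H^1(X)[\mu]$ be its restriction to the first copy of $\bar X$. Put $p^*=p_1^*+\epsilon p_2^*$. The restriction of $p^*v'$ to the first copy is $(1+\epsilon\varphi)v'=2v'$. So $u'-p^*v'$ comes from the graph. Both $\varphi$ and $w_{\mathfrak l}$ act on it by $\epsilon$, and therefore it is zero. Applying $j$, we find that a bounded multiple of $u$ equals $p^*v$, where $v=jv'$ and $\varphi v=-\epsilon v$.

View $v$ as a torsor on $\bar X$, and choose an isomorphism $\alpha$ from its Frobenius pull-back to $-\epsilon v$. Then $\alpha$ trivializes $p^*v$ on both copies of $\bar X$. The discrepancy at the node $y$ is, up to sign, the action of $\alpha^2$ on the fibre of $v$ at $y$. Now $\alpha^2$ descends $v$ to $\mathbf F$, and this action is the Frobenius of $y$ in the descended torsor. By class field theory for curves over $\mathbf F$, these Frobenius elements add up to zero on principal divisors. This proves the claim.

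Let $D$ be $T_0$ applied to the $\nu$-weighted sum over the full orbit of CM points on $X$. Suppose that its class has no $\pi_\mu$-component. Then a fixed Hecke operator, non-zero on $\pi_\mu$, takes $D$ to an $\OO$-combination of principal divisors. Reducing at $\mathfrak l$, we see that a bounded multiple of $\operatorname{per}(g)$ vanishes, contrary to the hypothesis. So the Heegner point of $(\pi_\mu,\nu)$ is non-zero. Its height is a multiple of the central derivative of the Rankin--Selberg $L$-function \cite[Theorem~1.2]{YZZ}. That function is $L(s,\mu\nu)L(s,\mu\nu^{-1})$, and its sign is $-1$.
\end{proof}

\section{The Pfaffian of the Selmer complex}\label{sec:pf}

This section constructs the algebraic counterpart of $\Theta_P$. Proposition~\ref{prop:pf}(iii) is the property which limits its pole.

Let $\chi:[\T]\to R^\times$ have type $(\Sigma,P)$ with $P\ne\emptyset$, and put $\Psi=\psi\chi$. For $v\mid3$, the local character is defined over $R_v=\Z_3[\omega]$ if $v\notin\Sigma$, and over $R_v=\Z_3[\omega][Z_v]/(N_v)$ if $v\in\Sigma$.

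\begin{lemma}\label{lem:at3}
The complex $R\Gamma(K_v,R_v(\Psi))$ is represented by $R_v\to R_v^4\to R_v$. There is a direct summand $\mathscr L_v\subset R_v^4$ of rank two such that $R_v\to\mathscr L_v$ is a subcomplex, is its own orthogonal complement, and specializes to $H^1_f[-1]$ at each character of $R_v$.
\end{lemma}

\begin{proof}
The residual character is trivial, so the residual cohomology has dimensions $1,4,1$. Take the minimal complex. At a character of $R_v$ the representation is the Tate module of a curve $E_m$, with $m\in\{1,2,4\}$. The preimage of $H^1_f$ is an isotropic direct summand of rank two, and its reduction is the image of $E_m(K_v)/\lambda$. This settles the case $v\notin\Sigma$.

For $v\in\Sigma$, the ring $R_v$ is the fibre product over $\mathbf F_3$ of two copies of $\Z_3[\omega]$, corresponding to $m=2$ and $m=4$. The image of $E_m(K_v)/\lambda$ is the sum of the descent images over $\Q_3$ for $\phi$ and its dual. By Lemma~\ref{lem:local} it is the same for both values of $m$. So the two summands glue.
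\end{proof}

Let $\mathcal C_P(\chi)$ be the Selmer complex \cite{N1} of $R(\Psi)$ with the following local conditions. Above $3$ we use Lemma~\ref{lem:at3}. For $w\in P$ we impose no condition at $w$ and the zero condition at $\bar w$. Elsewhere the classes are unramified. For a place $w$ above $P$, let $\mathfrak a_w\subset R$ be the ideal with $H^2(K_w,R(\Psi))=R/\mathfrak a_w$. It is generated by $\Psi(\tau_w)-1$ and $\Psi(\Fr_w)-Nw$, where $\tau_w$ generates tame inertia. If $\chi$ is unramified at $w$, then $\mathfrak a_w=(e_w)$.

\begin{proposition}\label{prop:pf}
\begin{enumerate}[label=\textup{(\roman*)}]
\item The complex $\mathcal C_P(\chi)$ is represented by $R^m\xrightarrow{M}R^m$ in degrees $1$ and $2$, where $M=M_P(\chi)$ is alternating and $m$ is bounded in terms of $K$ and $|P|$.
\item If $\chi$ is unramified at $w\in P$ and $P'=P\setminus\{w\}\ne\emptyset$, then $\det M_P=e_w^2\det M_{P'}$ up to a unit. At any prime of $R$ the coranks of $M_P$ and $M_{P'}$ differ by at most two.
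\item For every $w_0\in P$ one has $\Pf M_P\in\prod_{w\in P\setminus\{w_0\}}\mathfrak a_w$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\mathcal C=\mathcal C_P(\chi)$. The determinant pairing on $\operatorname{Ind}_K^FR(\Psi)$ is alternating with values in $R(1)$, and the local conditions are their own orthogonal complements. Poitou--Tate duality gives a skew isomorphism $\alpha:\mathcal C\simeq\mathcal C^\vee[-3]$ \cite[\S\S6.3, 6.6]{N1}. The zero condition at one place removes the residual cohomology in degree $0$, and duality removes it in degree $3$. So the minimal complex lies in degrees $1$ and $2$, and $m$ is the dimension of its residual $H^1$. On it $\alpha$ is an isomorphism of complexes. Since $2$ is invertible, we may replace $\alpha$ by the average of $\alpha$ and its transpose. The differential is then alternating in dual bases. This proves (i).

For (ii), compare both complexes with the one having the unramified condition at $w$ and the zero condition at $\bar w$. The two cones are the singular complex at $w$ and the unramified complex at $\bar w$. Up to a shift, each is $R\xrightarrow{e_w}R$.

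For (iii), let $\mathcal K=\bigoplus_{w\ne w_0}R\Gamma(K_w,R(\Psi))$. It is a sum of Koszul complexes $R\to R^2\to R$ on the generators of the $\mathfrak a_w$. Let $D:\mathcal K^1\to\mathcal K^2$ be its differential. Represent the localization $f:\mathcal C\to\mathcal K$ by matrices $f_1,f_2$, so that $f_2M=Df_1$.

The map $f_2$ is surjective. Indeed, its residual cokernel is dual to the group of global invariants which vanish at $\bar w_0$, and this is zero. After a change of basis, $f_2$ is the projection to the first co-ordinates, indexed by the $w\neq w_0$. The row $w$ of $M$ then has entries in $\mathfrak a_w$.

Under $\alpha$, the dual of $f$ is the natural map $\bigoplus_wR\Gamma(K_{\bar w},R(\Psi))[-1]\to\mathcal C$ in the definition of $\mathcal C$ as a cone. Its composite with the map to global cohomology is zero. Hence so is its composite with $f$. In degree two this says that $f_2f_1^{\,t}=Dh+h'D'$ for some $h,h'$, where $D'$ is the differential of $\mathcal K^\vee[-3]$ following $D^t$. As $D'D^t=0$,
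\[
 f_2Mf_2^{\,t}=-f_2f_1^{\,t}D^t=-DhD^t .
\]
Thus $M_{ww'}\in\mathfrak a_w\mathfrak a_{w'}$, and every term of the Pfaffian lies in $\prod_{w\ne w_0}\mathfrak a_w$.
\end{proof}

\section{The tame main conjecture}\label{sec:mc}

We now prove that $\Theta$ and $\Pf M$ agree up to a unit (Theorem~\ref{thm:mc}). Throughout this section $n$ has no inert bad place, and the set $\Sigma$ of places above $3$ where $n$ is not a cube has even cardinality.

Fix a non-empty finite set $S$ of split primes containing the bad ones, so that $\chi_n$ is a character of $R_S$. We take $S$ so large that
\begin{equation}\label{eq:large}
 (e_w:w\in S)=(3,\ \sigma-1:\sigma\in\Delta_\emptyset)\quad\text{in }R_\emptyset .
\end{equation}
This is possible by Chebotarev. Indeed $e_w=1-\chi(w)/\psi^c(w)$ and $\psi^c\equiv1\pmod3$, while the local unit $4$ at a place above $3$ gives an element of $G_K$ with $\chi=1$ and $\psi^c=4^{\pm1}$.

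\subsection{Families}
Fix a non-principal ultrafilter on the positive integers. Limits in $i$ are taken along it.

\begin{definition}
An \emph{auxiliary prime} $\ell$ is a sequence of split primes $\ell_i$ with $N\ell_i\equiv1\pmod{3^i}$, together with homomorphisms $x_{\ell,i}:[\T]\to\Z/3^i$ which are unramified outside $\ell_i$ and map $U_{\ell_i}$ to a subgroup of bounded index.
\end{definition}

For a list $Q=(\ell^1,\dots,\ell^r)$ of distinct auxiliary primes, put $\Lambda_Q=R_S[[X_1,\dots,X_r]]$. At stage $i$, multiply the tautological character of $R_S$ by $\prod_j(1+X_j)^{x_{\ell^j,i}}$. This is a character with values in $R_S[(\Z/3^i)^r]$, and every finite quotient of $\Lambda_Q$ is a quotient of this ring for large $i$. By compactness, the objects attached to $P=S\cup Q_i$ have limits $\Theta_Q$, $M_Q$, $e_w$ and $\mathfrak a_w$ over $\Lambda_Q$. Corollary~\ref{cor:pole}(ii) and Proposition~\ref{prop:pf} hold for the limits.

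We call $Q$ \emph{admissible} if $\psi(\Fr_{\ell^1})$ has infinite order, $x_{\ell^1}(\Fr_w)\ne0$ for all $w\in S$, and for each $j\ge2$ there is $j'<j$ with $x_{\ell^{j'}}(\Fr_{\ell^j})\ne0$. Then $e_{\ell^j}$ is a non-zero-divisor in $R_S[[X_1,\dots,X_{j-1}]]$ for all $j$. The matrix $M_Q$ has even size. Indeed, at stage $i$ its corank at the character $\chi_n$ is $s(n)$, which is even by Lemma~\ref{lem:parity}.

\subsubsection{Constructing auxiliary primes}\label{subsubsec:aux}
Let $h=\#\Cl$. Choose generators $t_j$ for the cyclic factors of $\Cl$, of orders $h_j$, and $\beta_j\in\T(F)$ with $t_j^{h_j}\in\beta_jU$. Put $K_i=K(\mu_{3^{i+1}h},\beta_j^{1/h})$. If $\ell_i$ splits completely in $K_i$, a surjection $U_{\ell_i}\to\Z/3^i$ extends to a homomorphism on $[\T]$ unramified elsewhere. By Chebotarev, any element of
\[
 \mathcal G=\prod_iG_{K_i}
\]
is therefore approximated, on any prescribed finite quotients, by the Frobenius elements of an auxiliary prime $\ell$ with $x_\ell$ totally ramified.

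For another split prime $w$, choose $\beta\in\T(F)$ with divisor $h(w-\bar w)$. Then $hx_\ell(\Fr_w)$ is, up to a unit, the value at $\Fr_\ell$ of the Kummer homomorphism of $\beta$. This homomorphism has infinite image on $\mathcal G$, as one sees on inertia at $w$. The same is true of $\psi$, and of $x_{\ell'}$ for any auxiliary prime $\ell'$ already chosen. Finitely many such homomorphisms take values of infinite order at a common element. It follows that admissible lists exist, and that any given auxiliary prime occurs as the second member of one.

\subsubsection{Points}
A \emph{point} $z$ is a local homomorphism from $\Lambda_Q$ to a complete discrete valuation ring $A$ with finite residue field. Let $\varpi$ be a uniformizer of $A$. For fixed $k$, the cohomology groups with coefficients in $(A/\varpi^k)(\Psi)$, unramified outside $3SQ_i$, have bounded order as $i$ varies. We take their ultralimit, and then the limit or colimit in $k$. This defines cohomology with coefficients in $T_z=A(\Psi)$ and $W_z=T_z\otimes\operatorname{Frac}(A)/A$. These operations are exact, so local and global duality are preserved.

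We call $z$ \emph{regular} if $\mathfrak a_w(z)\ne0$ at both places above each prime of $S\cup Q$. Let $N(z)\subset H^1(W_z)$ consist of the classes which are trivial above $S\cup Q$ and satisfy the condition of Lemma~\ref{lem:at3}. If $z$ is regular, the kernel of $M_Q(z)$ on $W_z^m$ has a filtration with graded pieces $N(z)$, a quotient of $\bigoplus H^0(K_{\bar w},W_z)$ and a submodule of $\bigoplus H^1(K_w,W_z)$. Each local group here has length $\val\mathfrak a_w(z)$. Hence $N(z)$ and $M_Q(z)$ have the same corank, and
\begin{equation}\label{eq:length}
 \val\det M_Q(z)\le\operatorname{length}N(z)+2\sum_{w\in S\cup Q}\val\mathfrak a_w(z).
\end{equation}
That corank is also the rank of the module $\Sel(z)\subset H^1(T_z)$ of classes satisfying the condition at $3$.

\subsection{Lowering the corank}

\begin{lemma}\label{lem:transverse}
Let $z$ be a regular point of $\Lambda_Q$ of corank $m$. Let $\ell$ be a further auxiliary prime, with places $w,\bar w$, whose Frobenius acts trivially on $T_z$. Suppose that $s\mapsto(s(\Fr_w),s(\Fr_{\bar w}))$ has rank two on $\Sel(z)$. If $A$ has characteristic $3$, suppose also that $x_\ell$ is totally ramified.

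Then there is a constant $C$ with the following property. Let $k\geq C$, and let $(z',t)$ be a point of $\Lambda_Q[[X]]$, with values in a finite extension of $A$, congruent to $(z,0)$ modulo $\varpi^k$. Suppose that $t\ne0$ and that $\Fr_\ell$ acts trivially on $T_{z'}$. Then, with lengths normalized by $\val\varpi=1$,
\[
 \operatorname{length}N(z',t)[\varpi^k]\le(m-2)k+C .
\]
In particular, the corank at $(z',t)$ is at most $m-2$ if $k$ is large.
\end{lemma}

\begin{proof}
Lift a class of $N(z',t)[\varpi^k]$ to a class $y$ with coefficients in $T_{(z',t)}/\varpi^k$. This module is a scalar extension of $T_z/\varpi^k$. The class $y$ satisfies the condition at $3$, and its localizations above $S\cup Q$ are killed by a bounded power of $\varpi$.

At $w$ and $\bar w$, the class $y$ is the image of an invariant of $W_{(z',t)}$. If $x_\ell$ maps the decomposition group onto $3^b\Z_3$, then $y$ is locally a multiple of the cocycle
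\[
 \frac{(1+t)^{x_\ell}-1}{(1+t)^{3^b}-1}\equiv3^{-b}x_\ell\pmod t .
\]
By our assumptions, the restriction of this homomorphism to inertia has bounded valuation in $A$.

Pair $y$ with the conjugates of the classes in $\Sel(z)$. By global duality and the rank hypothesis, the residues of $y$ at $w$ and $\bar w$ are killed by a bounded power of $\varpi$. Hence so are its localizations there. Thus, up to bounded length, the classes $y$ lie in the part of $\Sel(z)/\varpi^k$ which vanishes at $w$ and $\bar w$.
\end{proof}

\begin{lemma}\label{lem:choice}
Let $Q$ be admissible, and let $z$ be a regular point of corank $m\ge2$. If $A$ has characteristic $3$, suppose that $X_1(z)\ne0$. There is an admissible list $Q^+=(Q,\ell',\ell)$, with new variables $X',X$, such that $M_{Q^+}$ has corank at most $m-2$ at every point $(z',0,t)$ sufficiently close to $(z,0,0)$ with $t\ne0$.
\end{lemma}

\begin{proof}
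Let $\Psi_z$ be the limit character on $\prod_iG_K$. The characters $\Psi_z$ and $\Psi_z/\Psi_z^c$ have infinite order on $\mathcal G$. In characteristic zero this is seen on inertia at $3$, and otherwise on inertia at $\ell^1$. Choose $\ell'$ with $\Psi_z(\Fr_{\ell'})\ne1$ and $x_{\ell^1}(\Fr_{\ell'})\ne0$. Then $(z,0)$ is regular and has the same Selmer module as $z$.

Let $\mathcal G_0\subset\mathcal G$ be the subgroup of sequences which at stage $i$ fix $E_1[3^i]$ and the characters defining $\Lambda_Q$. It is normal in $\prod_iG_K$ and stable under $c$. Bounded powers of all elements are central in the quotient. Since $\Psi_z$ has infinite order, restriction to $\mathcal G_0$ is injective on $\Sel(z)\otimes\operatorname{Frac}A$.

Take independent classes $s_1,s_2\in\Sel(z)$. On $\mathcal G_0$ they are homomorphisms equivariant for $\Psi_z$, and their conjugates are equivariant for $\Psi_z^c\ne\Psi_z$. So the image of $(s_1,s_2,s_1^c,s_2^c)$ is an additive group spanning $(\operatorname{Frac}A)^4$. A non-zero quadratic form cannot vanish on such a group, as $2$ is invertible. Choose $\sigma\in\mathcal G_0$ with $(s_1s_2^c-s_2s_1^c)(\sigma)\ne0$. After multiplying $\sigma$ by an inertia element at $\ell'$, we also have $x_{\ell'}(\sigma)\ne0$. Let $\Fr_\ell$ approximate $\sigma$, and apply Lemma~\ref{lem:transverse}.
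\end{proof}

\subsection{The divisibility}

\begin{proposition}\label{prop:div}
Every admissible list extends to an admissible list $Q$ for which $\Pf M_Q$ divides $\Theta_Q$ in $\Lambda_Q$.
\end{proposition}

\begin{proof}
\emph{Characteristic $3$.} Reduce $M_Q$ modulo the maximal ideal of $R_S$, and let $m$ be its generic corank. This number is even. There is a regular point of characteristic $3$ with corank $m$ and $X_1\ne0$. If $m>0$, Lemma~\ref{lem:choice} lowers the generic corank. So we may extend the list until $m=0$. Then $\Pf M_Q$ is a non-zero-divisor in $\Lambda_Q/\pi$, and $\Lambda_Q/\Pf M_Q$ has no $\pi$-torsion. It remains to prove the divisibility after inverting $3$.

\emph{Characteristic $0$.} Fix a character of $R_S$, and work on the corresponding component of $\Lambda_Q[1/3]$, which is a regular domain. We show that $f_Q=\Theta_Q^2/\det M_Q$ has no pole, for $Q$ and all its admissible extensions. The function $f_Q$ changes by a unit when we remove from $S$ the primes at which the character is unramified, and we do so. By admissibility, the points which are not regular then lie in codimension at least two.

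Suppose that some $f_Q$ has a pole. Among all extensions of the list and all polar prime divisors, choose a divisor $\mathcal D$ with minimal generic corank $m$. Then $m$ is even and positive. Let $z\in\mathcal D$ be a general point, with values in some $\OO'$.

Let $z'$ be an $\OO'$-point near $z$. The local groups above $S\cup Q$ have bounded length. By Proposition~\ref{prop:first}, a bounded multiple of $\Theta_Q(z')$ kills $N(z')$, and hence kills the kernel of $M_Q(z')$. Thus $\Theta_QM_Q^{-1}$ is bounded near $z$, and so has no pole along $\mathcal D$. If $m=2$, then at the generic point of $\mathcal D$ the matrix $M_Q$ is the sum of an invertible block and an alternating block of size two. In that case $\Pf M_Q$ divides $\Theta_Q$ along $\mathcal D$, a contradiction.

So $m\ge4$. Take $Q^+$ as in Lemma~\ref{lem:choice}. The function $f_{Q^+}$ is not regular at $z^+=(z,0,0)$. Otherwise we could put $X=0$ and then $X'=0$, cancel the non-zero Euler factors, and find that $f_Q$ is regular at $z$. Let $\mathcal D^+$ be a polar prime divisor through $z^+$, and let $\mathcal Z$ be an irreducible component of $\mathcal D^+\cap\{X'=0\}$ through $z^+$.

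If $X$ does not vanish on $\mathcal Z$, then $\mathcal Z$ has points with $X\ne0$ arbitrarily close to $z^+$. Their corank is at most $m-2$. If $X$ vanishes on $\mathcal Z$, then $\mathcal Z=\{X'=X=0\}$ for reasons of dimension. Its generic corank is at most two, by Proposition~\ref{prop:pf}(ii). In both cases $\mathcal D^+$ has generic corank less than $m$, which contradicts minimality.
\end{proof}

\subsection{The equality}

\begin{theorem}\label{thm:mc}
Let $Q_0$ be empty or consist of one auxiliary prime. Then $\Theta_{Q_0}^2$ and $\det M_{Q_0}$ generate the same ideal of $\Lambda_{Q_0}$.
\end{theorem}

\begin{proof}
Choose an admissible list beginning with $(\ell^1,Q_0)$, and extend it to a list $Q$ as in Proposition~\ref{prop:div}. Write $\Theta_Q=f\cdot\Pf M_Q$ with $f\in\Lambda_Q$. We show that $f$ is a unit.

For $j=r,\dots,1$ in turn, put $X_j=0$ and divide by $e_{\ell^j}$. Then project to $R_\emptyset$ and divide by the $e_w$ for $w\in S$. All these factors are non-zero-divisors. This process takes $\Theta_Q$ to the element $\Theta_\emptyset\in\frac13R_\emptyset$ of \S\ref{sec:pole}. It takes $\Pf M_Q$ to an element $y\in R_\emptyset[1/3]$, and
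\[
 3\Theta_\emptyset=f_0\cdot3y,
\]
where $f_0$ is the image of $f$. By Proposition~\ref{prop:pf}(iii), $e_{w_0}y\in R_\emptyset$ for every $w_0\in S$. So \eqref{eq:large} gives
\[
 3y\in R_\emptyset,\qquad(\sigma-1)\cdot3y\in3R_\emptyset\quad(\sigma\in\Delta_\emptyset).
\]
Thus the maximal ideal of $R_\emptyset$ multiplies $3y$ into $\pi R_\emptyset$. But $3\Theta_\emptyset\notin\pi R_\emptyset$. Hence $f_0$ is a unit, and so is $f$.

Now $\Theta_Q^2$ and $\det M_Q$ generate the same ideal. Remove the primes $\ell^j$ after $Q_0$ in decreasing order, and then remove $\ell^1$. By Corollary~\ref{cor:pole}(ii) and Proposition~\ref{prop:pf}(ii), each step divides both sides by the same non-zero-divisor.
\end{proof}

\part{The converse theorem}

\section{Proofs of the main results}\label{sec:end}

We first pass to a quadratic extension over which Theorem~\ref{thm:mc} applies. This settles corank zero. For corank one we differentiate at an inert prime and use Proposition~\ref{prop:second}.

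We use the theorem of Gross--Zagier and Kolyvagin over $F$: if $E_n$ or a quadratic twist of it has analytic rank at most one, then its Mordell--Weil rank equals its analytic rank and its Tate--Shafarevich group is finite \cite{YZZ,N2,FH}. The Shimura curves required there exist because the representation is supercuspidal above $3$. It therefore suffices to compute the analytic rank.

\subsection{A quadratic base change}
Let $n$ be as in Theorem~\ref{thm:main}. Consider the totally real quadratic extensions $F'/F$ which are split above $3$, and in which the inert bad primes remain prime. Let $\eta$ be the character of $F'/F$, and put $K'=KF'$. Over $F'$, the element $n$ satisfies the hypotheses of \S\ref{sec:mc}. By Lemma~\ref{lem:parity}, every such twist $E_n^\eta$ has root number $(-1)^{s(n)}$.

By \cite[Theorem~B]{FH}, a family of quadratic twists defined by finitely many local conditions, and having constant sign, contains infinitely many members of the least analytic rank allowed by that sign. So we may choose $F'$ such that $E_n^\eta$ has analytic rank $s(n)$. The Selmer corank of $E_n$ over $F'$ is then $2s(n)$.

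Fix a finite set $P$ of places of $F$ containing those above $6$ and those ramified in $\chi_n$ or $\eta$. Let $S$ be the set of primes of $F'$ above $P$ which split in $K'$. We enlarge $P$ so that \eqref{eq:large} holds over $F'$.

\begin{proof}[Proof of Theorem~\ref{thm:main} for $s(n)=0$]
Apply Theorem~\ref{thm:mc} over $F'$ with $Q_0=\emptyset$. The determinant is non-zero at $\chi_n$, so $\Theta_S(\chi_n)\ne0$ and $\widetilde\Theta_S(\chi_n)\ne0$. By (W4), $L(1,E_n/F')\ne0$. Hence $L(1,E_n/F)\ne0$.
\end{proof}

\subsection{The inert prime}

\begin{lemma}\label{lem:inert}
Let $\mathfrak l\nmid6$ be inert, of norm $q$, and let $\xi$ be unramified at $\mathfrak l$. Suppose that $\delta$ lies in the class which admits no fixed vector at $\mathfrak l$. Let $\sigma$ generate the norm-one subgroup $Z\subset\mathbf F_{q^2}^\times$. There are local vectors $\mathbf v,\mathbf v'$ on which $\T(F_{\mathfrak l})$ acts through $Z$, with $\mathbf v$ and $\overline{\mathbf v'}$ integral, such that
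\[
 \sum_{u\in Z}r(u)\mathbf v=\sum_{u\in Z}r(u)\mathbf v'=0,\qquad
 \sum_{u\in Z}\langle r(u)\mathbf v,\mathbf v'\rangle[u]=[\sigma]-[1].
\]
\end{lemma}

\begin{proof}
There is a lattice in $K_{\mathfrak l}$ of index $q^2$ in its dual. Its fixed vectors form the $q$-dimensional Heisenberg representation of $\mathbf F_{q^2}$, on which the torus acts through $Z$. Let $\mathcal H$ be the module of integral vectors in this space. The operators $\rho(x)$, for $x\in\mathbf F_{q^2}$, are a basis of $\operatorname{End}\mathcal H$, and $Z$ permutes them freely apart from $x=0$. So the commutant of $Z$ on the reduction of $\mathcal H$ has dimension $q$, which means that $\mathcal H$ is a cyclic module. As there is no fixed vector, $\mathcal H$ is the quotient of $\Ob[Z]$ by the norm element. The inner product identifies the dual of $\mathcal H$ with the vectors whose conjugates are integral. Thus every integral function on $Z$ with sum zero is a matrix coefficient of the required kind.
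\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $s(n)=1$]
\emph{Step 1: the primes.} Let $s$ and $s^\eta$ span the rational Selmer groups over $K$ of $\psi\chi_n$ and $\psi\chi_n\eta$. The field $K_\infty=K(E_n[3^\infty])$ is pro-$3$ over $K$, so it does not contain $F'$. The maps
\[
 \tau\mapsto s((c\tau)^2),\qquad\tau\mapsto s^\eta((c\tau)^2)
\]
are non-zero homomorphisms on $G_{K_\infty F'}$, as in the last step of Proposition~\ref{prop:first}. On the other coset of this group in $G_{K_\infty}$ they are non-constant affine maps. Choose $\tau$ in that coset at which neither vanishes.

Choose primes $\mathfrak l_i$ of $F$ whose Frobenius elements tend to $c\tau$, with $N\mathfrak l_i\equiv-1\pmod{3^i}$. They are inert in both $K$ and $F'$. Let $x_i:[\T]\to\Z/3^i$ be obtained by raising to the power $\#\Cl\cdot\#\mu(K)$ and taking a discrete logarithm at $\mathfrak l_i$. The primes $\mathfrak l_i\OO_{F'}$ split in $K'$. With the characters $x_i\circ N_{K'/K}$ they form an auxiliary prime $\ell$ of $F'$.

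\emph{Step 2: the order of vanishing over $F'$.} The classes $s$ and $s^\eta$ span $\Sel(\chi_n)$ over $K'$. They have opposite signs under $\operatorname{Gal}(K'/K)$, which exchanges the two places above $\ell$. So Lemma~\ref{lem:transverse} applies with $m=2$. It shows that $N(\chi_n,t)$ has bounded length for small $t\ne0$. By \eqref{eq:length}, $\det M_\ell(\chi_n,X)$ vanishes to order at most two at $X=0$. By Theorem~\ref{thm:mc}, $\Theta_\ell(\chi_n,X)$ vanishes to order at most one.

Consider sequences $a=(a_i)$ with $a_i\in\overline\Q_3[\Z/3^i]$ and bounded denominators. Expand $a_i$ in powers of $X=[1]-[0]$, and let $\ord a$ be the least $j$ such that the coefficient of $X^j$ does not tend to zero. This is additive in products. Let $a^*$ be obtained by conjugating the coefficients and inverting the group elements. Let $\widetilde\Theta$ be the sequence of theta elements over $F'$ at $\chi_n$, before $\mathrm{pr}$ is applied. We have shown that $\ord\widetilde\Theta\le1$. The whole argument also applies with $\iota$ replaced by its composite with complex conjugation, which changes $\widetilde\Theta$ only by a fixed complex scalar. Hence
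\begin{equation}\label{eq:ord}
 \ord(\widetilde\Theta\,\widetilde\Theta^*)\le2 .
\end{equation}

\emph{Step 3: descent to $F$.} Let $\xi$ be $\psi\chi_n$ or $\psi\chi_n\eta$. Its root number is $-1$. By (W3) there is a totally positive $\delta_i$ admitting fixed vectors at all non-split places except $\mathfrak l_i$. Multiplying by a norm, we make $\delta_i$ close to a fixed element at the places of $P$.

Let $\mathbf x:[\T]\to\OO[\Z/3^i]^\times$ be the tautological character given by $x_i$. Define a vector $\Phi$ as follows. At the non-split places of $P$ take fixed invariant vectors, integral away from $3$. At the split places of $P$ take $\xi_w^{-1}1_{\OO_w^\times}$. At $\mathfrak l_i$ take $\sum_{u\in Z}\mathbf x(u)r(u)\mathbf v$, and elsewhere take lattice vectors. Define $\Phi'$ in the same way with $\mathbf v'$. Let $I_\xi$ and $I'_\xi$ be their periods for $r_{\delta_i,\xi\mathbf x}$. By Lemma~\ref{lem:bounded}, applied to both embeddings, $I_\xi$ and $I_\xi'^*$ have bounded denominators. By Lemma~\ref{lem:inert}, each has order at least one.

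In (W4), the place $\mathfrak l_i$ contributes $N\mathfrak l_i\cdot(\mathbf x(\sigma)-1)$. The other local factors are independent of the character of $\Z/3^i$ and have bounded valuation. The $L$-function over $K'$ is the product of the two $L$-functions over $K$. Comparing values at all characters of $\Z/3^i$, we obtain
\[
 (\mathbf x(\sigma)-1)^2\,\widetilde\Theta\,\widetilde\Theta^*=b_i\prod_\xi I_\xi I_\xi'^*,
\]
with scalars $b_i$ of bounded valuation. By \eqref{eq:ord}, the left side has order at most four. Thus each of the four factors on the right has order exactly one. In particular $\ord I_{\psi\chi_n}=1$.

\emph{Step 4: the Heegner point.} Form the function $g$ of \S\ref{subsec:g} over $F$, with $\chi_1=\chi_n\mathbf x$ and with $\Phi_1$ the vector $\Phi$ for $\xi=\psi\chi_n$. Multiply it by a fixed scalar to make it integral. Its values lie in the augmentation ideal $\mathcal I$ of $\Ob[\Z/3^i]$. Let $\bar g$ be its image in $\mathcal I/\mathcal I^2\simeq\Ob/3^i$. This is a $(\mu,\nu)$-form for the fixed characters with $\mu\nu=\psi\chi_n$ and $\mu\nu^{-1}=\psi\chi_2$.

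Away from $\mathfrak l_i$, the local Hermitian spaces and vectors are independent of $i$, up to isometry and scalars. So the quaternion algebra and the level are fixed there. At $\mathfrak l_i$ the algebra is ramified. The compact group $\mathrm U(V_{\mathfrak l_i})$ is generated by $\T\times\T$ and its pro-unipotent radical. The radical acts trivially on the vectors fixed by the maximal integral lattice of $V_{\mathfrak l_i}$, which include ours. The torus acts on $g$ through powers of $\mathbf x$, and so fixes $\bar g$. Thus $\bar g$ has maximal level at $\mathfrak l_i$, and is a function on $Y_{\mathfrak l_i}$.

By (G1) and Step~3, $\operatorname{per}(\bar g)$ has bounded valuation for infinitely many $i$. Composing $\bar g$ with a suitable $\OO$-linear map $\Ob\to\OO$ preserves this. By Proposition~\ref{prop:second}, $L(s,\psi\chi_n)L(s,\psi\chi_2)$ has a simple zero at $s=1$. The first factor is $L(s,E_n/F)$, and it vanishes there because its sign is $-1$. Its zero is therefore simple.
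\end{proof}

\subsection{The corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:criterion}]
Lemma~\ref{lem:parity} gives $s(n)=1$, and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:primes}]
Let $\mathfrak X$ be the Galois group of the maximal elementary abelian $3$-extension of $F$ unramified outside $3$. It is dual to $\Sel_\phi(E_1)$. If $a=\dim\mathfrak S(1)$, then $\dim\mathfrak X=a+1$ by \eqref{eq:GW}. Over $K$, this extension is linearly disjoint from the Kummer extension of $\mathfrak S(1)$, because $c$ acts on the two Galois groups with opposite signs. So there are split primes $\mathfrak p_1,\dots,\mathfrak p_a$, with independent Frobenius elements in $\mathfrak X$, such that no non-trivial element of $\mathfrak S(1)$ is a cube at all of them. Let $\mathfrak m$ be their product.

The inert primes $\mathfrak q$ for which $\mathfrak m\mathfrak q$ has trivial image in $\mathfrak X$ have positive density. For each of them, class field theory gives an $n$ which is a unit and a cube above $3$, with $(n)=\mathfrak m\mathfrak q\mathfrak b^3$. Then $t(n)=1$. The divisor of an element of $\mathfrak S(n)$ gives a relation in $\mathfrak X$, so that element is a power of $n$ times an element of $\mathfrak S(1)$. The latter is a cube at every $\mathfrak p_j$, and hence trivial. Thus $\mathfrak S(n)$ is generated by $n$.

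The elements of $\mathfrak S(1)$ give unramified cubic extensions of $K$. If the class number of $K$ is prime to $3$, then $a=0$ and $\mathfrak X$ is the Galois group of $F(\cos(2\pi/9))/F$. The condition on $\mathfrak q$ is then $N\mathfrak q\equiv8\pmod9$.
\end{proof}

\end{document}
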